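# One island and one Bernoulli sea in Dreitlein's billiards near the transition to hard chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dreitlein's billiards are studied just below the parameter at which their last island disappears. For a set of parameters of Hausdorff dimension one, we prove that the phase space consists of exactly one KAM island and one chaotic sea, which is hyperbolic and Bernoulli. The volume of the island obeys a square-root law with an explicit constant. Almost all eigenfunctions are uniform on the sea, and the mean weight they lose from it obeys the same law.

---

Percival [1] and Berry and Robnik [2] proposed that the high-lying states of a mixed system are organized by the division of its phase space into regular and chaotic regions. Rim, Lee, Yim and Lee [3] examined this link numerically for Dreitlein's billiards. Just below a critical parameter they saw one island in a connected chaotic sea, and they found a jump in the level spacing exponent close to where the island vanishes.

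Such a division has rarely been proved. Wojtkowski [4] treated a piecewise linear map, and Liverani [5] constructed smooth maps with coexistence. Bunimovich's mushrooms [6] are sharply divided, but their islands are pieces of integrable billiards. Bunimovich, Casati, Prosen and Vidmar [7] proposed producing a sharp division by cutting a KAM billiard, and related convex tables were explored in [8]. More recently, positive entropy was obtained for the standard map [9] and for a dense set of convex tables [10], and certain asymmetric lemons were proved ergodic [11]. Positive entropy alone neither identifies the chaotic region nor excludes further islands. We know of no earlier proof that the complement of a KAM island in an explicit convex billiard is a single chaotic component.

In this Letter we give such a proof for the family of [3]. The table $D$ is the square $[-1,1]^2$ with its vertical sides replaced by outward circular arcs of radius $R$. Put
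$$\lambda=e^{-d},\qquad d=\sqrt{R^2-1},\qquad \lambda_c=e^{-1},\qquad b=d-1=\ln(\lambda_c/\lambda).$$
The right arc has centre $(-b,0)$ and the left arc has centre $(b,0)$. Let $F$ be the collision map.

**Theorem.** *There is a set $E\subset(0,\lambda_c)$, of Hausdorff dimension one in every left neighbourhood of $\lambda_c$, such that the following hold for $\lambda\in E$.*

*(a) The horizontal period-two orbit lies in an invariant island. The island is a pair of closed discs, bounded by analytic curves on which $F^2$ is conjugate to an irrational rotation.*

*(b) On the complement of the island, called the sea, $F$ has a positive Lyapunov exponent almost everywhere and is Bernoulli.*

*(c) The island occupies the fraction*
$$\rho(\lambda)=\frac{2^{15/4}}{\pi(\pi+2)}\left(\int_0^{\pi/4}\sqrt{2\cos\vartheta-\sqrt2}\;d\vartheta\right)\sqrt b+O(b)$$
*of the Liouville measure of the flow.*

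The defocusing criterion [12] fails for every $b>0$. The difficulty comes from orbits that follow the edge of the island for an arbitrarily long time. We control them by an arithmetic condition on that edge. Below, $b>0$ is small, and implied constants are independent of $b$ unless stated otherwise.

We begin with the linearized classical dynamics. Reflection in the flat sides unfolds $D$ into a channel whose arcs have centres $(\mp b,2j)$. A line has direction $e=(\cos\varphi,\sin\varphi)$ and angular momentum $\ell=(p-c)\times e$ about a centre $c$, where $p$ is any of its points. An infinitesimal beam is described by $(\xi,\eta)=(\delta\varphi,-\delta\ell)$. Its width at distance $r$ past the foot of the perpendicular from $c$ is $q=\eta+r\xi$.

A collision with an arc has coordinates $z=(\vartheta,\psi)$. Here $\vartheta$ is the polar angle from the axis of that arc, $|\vartheta|\le\alpha$ with $\sin\alpha=1/R$, and $\ell=R\sin\psi$. Then
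$$\xi_{\rm in}=\delta\vartheta+\delta\psi,\qquad \xi_{\rm out}=\delta\vartheta-\delta\psi,\qquad \eta=-R\cos\psi\,\delta\psi. \tag{1}$$
A reflection, and a flight from an arc with centre $c$ to one with centre $c'$, therefore act on $(\xi,\eta)$ by
$$U(g)=\begin{pmatrix}1&g\\0&1\end{pmatrix},\quad g=\frac{2}{R\cos\psi},\qquad L(\kappa)=\begin{pmatrix}1&0\\\kappa&1\end{pmatrix},\quad \kappa=(c'-c)\cdot e.$$

There are three kinds of flight between arcs:

- A *chord* joins an arc to itself and has $\kappa=0$.
- A *direct* flight joins opposite arcs without meeting a flat and has $\kappa=-2b|\cos\varphi|$.
- A *reflected* flight meets the flats $j\ge1$ times and has $\kappa=2j|\sin\varphi|-2b|\cos\varphi|$.

A chord is at distance at least $d>1$ from its centre. A direct flight is at distance at most $1$ from both centres. Since reflection preserves $|\ell|$, these two kinds are never adjacent. Thus a *block*, meaning a maximal run of collisions with no reflected flight, is a single collision, a run of chords, or a run of direct flights.

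Put $h=\sqrt{b/R}$. Direct flights are described by the map $P$,
$$\sin\psi'=\sin\psi+2h^2\sin(\vartheta-\psi),\qquad \vartheta'=\vartheta-\psi-\psi'. \tag{2}$$
We also use $P$ for $|\vartheta|>\alpha$, where it describes virtual collisions with the continued circles. It commutes with $z\mapsto-z$ and is reversed by $\psi\mapsto-\psi$. Write $u=\cos2\alpha=b+O(b^2)$, and let $\|\cdot\|$ denote distance to the integers.

**Lemma 1.** *Let $N$ be large and $\gamma=N^{-1/4}$. For a set of $b$ of dimension $1-O(\gamma)$, with $h\asymp1/N$, the map $P$ has an invariant analytic circle $\Gamma=-\Gamma$ whose extreme points in $\vartheta$ are $(\pm\alpha,0)$. Modulo $\pm$, its rotation number is $1/T$, where $N<T<N+1$ and*
$$\|kT\|\ge\frac\gamma k\quad(k\ge1),\qquad \|kT-\tfrac u2\|,\ \|kT-u\|\ge\frac\gamma k\quad(1\le k\le N^{5/2}). \tag{3}$$
*Near $\Gamma$, modulo $\pm$, there are coordinates $s\in\mathbb R/T\mathbb Z$ and $|I|<\varepsilon_0$ in which*
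$$P(s,I)=(s+\Omega(I),I)+O(h^{20}I^4),\qquad \Omega(0)=1,\quad -\Omega'\asymp1. \tag{4}$$
*The remainder has derivative $O(h^{20}|I|^3)$, and the point $(0,I)$ is $(\vartheta,\psi)=(\alpha+I,0)$.*

*Proof.* In the variables $\vartheta$ and $y=h^{-1}\sin\psi$, the map $P$ is analytic and area preserving. Up to $O(h^2)$ it is the time-$h$ map of the pendulum
$$\dot\vartheta=-2y,\qquad \dot y=2\sin\vartheta.$$
We use two standard results.

- For every $n$, such a map is within $O(h^n)$ of the time-$h$ map of an analytic Hamiltonian $H_h$ that is $O(h)$-close to the pendulum's [13].
- Suppose an analytic circle with Diophantine rotation number is invariant under an analytic exact symplectic twist map up to an error $\epsilon$. If $\epsilon$ is smaller than a fixed power of the twist and of the Diophantine constant, there is a locally unique invariant analytic circle with that rotation number. Its distance from the given circle is at most $\epsilon$ divided by such a power [14].

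The Hamiltonian $H_h$ is even. The half period $\tau(a,h)$ of its orbit through $(a,0)$ satisfies $\partial_a\tau>0$ near $a=\pi/4$, so the twist is of order $h$.

Suppose $T\in(N,N+1)$ satisfies the first condition in (3). Then $1/T$ is Diophantine with constant at least $h^2$. Taking $n$ large, we obtain an invariant circle $\Gamma(T,h)$ within any prescribed power of $h$ of the orbit with $\tau=hT$. Applying the second result to this circle at a nearby $h$ shows that it is Lipschitz in $h$ for fixed $N$.

Birkhoff averaging at the circle, through fourth order, gives (4). Each step solves one cohomological equation and costs a fixed power of $h$. Reparametrizing $I$ and shifting $s$ by a function of $I$ gives the stated normalization. The map $(hs,I)\mapsto(\vartheta,y)$ is then $O(h)$-close in $C^3$ to the corresponding phase–amplitude coordinates of the pendulum.

The mirror image of the circle under $\psi\mapsto-\psi$ encloses the same area, so it meets the circle. Both sets are minimal, so they coincide. Hence the unique rightmost point lies on $\psi=0$.

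Let $h_N$ solve $Nh=\tau(\alpha,h)$, and let $u_N$ be the corresponding value of $u$. As $h$ crosses the interval $h_N\pm CN^{-2}$, the rightmost point passes $\alpha$. Choose $h=h(T)$ where it equals $\alpha$. Then $u=u_N+O(N^{-3})$.

Next choose an irrational $T_0\in(N,N+1)$ with
$$\|kT_0-iu_N/2\|\ge3\gamma/k\qquad(i=0,1,2;\ 1\le k\le N^4).$$
The excluded set has measure $O(\gamma\log N)$, so this is possible. The partial quotients of $T_0$, up to the first convergent with denominator above $N^4$, are at most $1/(3\gamma)$. Keep these, and let all later ones vary freely below $1/(3\gamma)$. The resulting numbers $T$ are within $N^{-8}$ of $T_0$ and satisfy (3). They form a set of dimension $1-O(\gamma)$, by Jarník's theorem that the numbers with partial quotients at most $A$ have dimension $1-O(1/A)$ [15].

It remains to transfer this dimension to $b$. Fix $N$ and let $\delta=|h(T)-h(T')|$ be small. At the parameter $h(T')$, the corner point is $O(\delta)$ from $\Gamma(T,h(T'))$. By the normal form, over $n\asymp1/\delta$ steps its orbit makes $n/T+O(1)$ turns. It lies on $\Gamma(T',h(T'))$, so it also makes $n/T'+O(1)$ turns. Thus $|T-T'|=O(\delta)$, and $T$ is a locally Lipschitz function of $b$ on the chosen set. ∎

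Let $E$ consist of the corresponding $\lambda$ for all large $N$. The disc bounded by $\Gamma$ lies in $|\vartheta|\le\alpha$, so its flights are real, which proves (a).

On each arc the island has symplectic area
$$4Rh\int_0^{\pi/4}\sqrt{2\cos\vartheta-\sqrt2}\,d\vartheta+O(b).$$
Its flights have length $2R+O(b)$, and the total flow volume is $2\pi|D|=2\pi(\pi+2)+O(b)$. This proves (c).

We turn to the *layer* $0<I<\varepsilon_0$ just outside the island. Write $I=bw^2$ and $\zeta=bs$. For $|s|\le2w$, Taylor expansion of the pendulum coordinates gives
$$\vartheta-\alpha=b(w^2-s^2)+O(bw^2(h+hw)),\qquad \psi=bs\,(1+O(h+hw)),$$
$$\begin{aligned}d\vartheta&=(1+O(hw))\,dI-(2s+O(hw+hw^2))\,d\zeta,\\ d\psi&=O(h^2w)\,dI+(1+O(h+hw))\,d\zeta.\end{aligned} \tag{5}$$
For small $\varepsilon_0$, the virtual collisions on the level $I$ therefore form an interval, the *window*. It contains $|s|\le w/2$ and is contained in $|s|\le2w$.

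If $w\ge8$, an orbit lands in the window on its first passage. For bounded $w$, condition (3) makes the points $kT$ with $k\lesssim1/(\gamma w)$ a $w/4$-dense set modulo one. Indeed, the first convergent denominator above $8/w$ is at most $8/(\gamma w)$. After $m$ steps and $k$ turns, (4) gives
$$s_m-s_0=m-kT+O(hkw^2), \tag{6}$$
and the error is $o(w)$ in this range of $k$. Hence every orbit in the layer reaches the window with
$$k\lesssim\max\{1,1/(\gamma w)\}. \tag{7}$$
The derivative over these steps is
$$(\delta I,\delta\zeta)\mapsto(\delta I,\ \delta\zeta-\chi\,\delta I),\qquad \chi>0,\quad\chi\asymp hk. \tag{8}$$
Since $m\lesssim h^{-2}/\min(w,1)$, the remainder in (4) contributes only $O(h^{10}\min(w,1))$ to these formulas. We absorb it in the other errors.

Fix a small $\psi_*$ and a large $K$. A block of direct flights is *slow* if $|\psi|<\psi_*$ throughout. By (2), any other direct block has $O(1/\psi_*)$ collisions.

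Denote the collisions of a slow block by $z_1,\dots,z_{m-1}$, and add the virtual ends $z_0=P^{-1}z_1$ and $z_m=Pz_{m-1}$. Both adjacent flights are nearly diagonal and have $\kappa\approx\sqrt2$. The block is *deep* if $|\psi_0|+|\psi_m|\le Kb$. It then lies in the layer, with $w\lesssim K$.

Let $M$ be the product of the matrices of a block, from its first reflection to its last. A block of chords has $M=U(G)$, where $G$ is the sum of its $g$'s. We also allow a trajectory to start or end at a corner, regarded as an endpoint of the arc. A slow block may then have that corner as $z_0$ or $z_m$.

**Lemma 2.** *A deep block is preceded and followed by blocks of chords with $G,G'\gtrsim(b^2+bw^2)^{-1}$. Let $Z=L(\kappa')ML(\kappa)$ include its two adjacent flights. Then $|Z_{21}|\gtrsim h^3$ and*
$$\frac{1+|Z_{11}|}{G'}+\frac{|Z_{22}|}{G}+\frac{|Z_{12}|}{GG'}=o(|Z_{21}|). \tag{9}$$
*If the block starts at a corner, the beam issuing from that corner reaches the next block with $|\xi|/G'=o(|\eta|)$. If it both starts and ends at corners, this beam does not refocus at the end.*

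*Proof.* By symmetry take $\vartheta_m>\alpha$. The exit flight has direction $\varphi=\vartheta_m+\psi_m$ and meets the next arc of the channel with
$$\sin\psi'=\sin\psi_m+2\sin\alpha\cos\varphi.$$
We have $\vartheta_m-\alpha=O(bw^2)$, $\psi_m=O(bw)$ and $2\sin^2\alpha=1-u$. Hence $\theta=\cos\psi'$ satisfies $\theta^2\lesssim b^2+bw^2$. The orbit slides along the whole arc in $\gtrsim1/\theta$ reflections, each with $g\asymp1/\theta$. This gives the bound on $G'$, and time reversal gives that on $G$.

Changing from the centre of the preceding arc to that of the virtual collision applies $L(2|\sin\varphi|)$. By (1), the entering beam $(\xi,\eta)=(1,0)$ becomes
$$(\delta\vartheta_0,\delta\psi_0)=(u_0,u_0-1),\qquad u_0=1-\frac{2|\sin\varphi|}{R\cos\psi_0}=u+O(bw).$$
Likewise the outgoing $\eta$ equals
$$R\cos\psi_m\,[(1-u_1)\,\delta\vartheta_m-u_1\,\delta\psi_m],\qquad u_1=u+O(bw).$$
The same expressions with $u_0=0$ or $u_1=0$ describe a beam issuing from a corner, or the width of a beam at a corner. The errors $O(bw)$ will be absorbed below, so we take $u_0,u_1\in\{0,u\}$.

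By (5), the entering vector is $(\delta I,\delta\zeta)=(x_0,-1+O(h))$, and the bracket is $(1+O(h))\,\delta I-x_1\,\delta\zeta$. Here
$$x_0=u_0-2s_0+O(h(w+u_0)),\qquad x_1=u_1+2s_m+O(h(w+u_1)).$$
By (8), the bracket therefore has the value
$$X=x_0+x_1+\chi x_0x_1+O(h(w+u_0+u_1)). \tag{10}$$
When neither end is a corner, the same product of matrices gives
$$|Z_{21}|\asymp|X|,\quad Z_{11}=O(1+\chi|x_0|),\quad Z_{22}=O(1+\chi|x_1|),\quad Z_{12}=O(1+\chi).$$

*Suppose $w\ge b/20$.* Then $k\le N^{5/2}$ by (7). Equations (6), (7) and (10) yield
$$X=2\left(m-kT+\tfrac{u_0+u_1}2\right)+O\!\left(\frac{h}{\gamma^2k}\right).$$
Since $h/\gamma^2=o(\gamma)$, condition (3) gives $|X|\ge\gamma/k\gtrsim h^3$. Moreover $\chi|x_i|\lesssim h/\gamma$, and $1/G,\,1/G'\lesssim bw\lesssim b/(\gamma k)$. All the assertions follow.

If both ends are corners, this calculation uses only the first condition in (3) and is valid for every $w$. (A single flight between corners plainly does not refocus.)

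*Suppose $w<b/20$.* If neither end is a corner, then $x_0,x_1\in[0.7b,1.3b]$. The three main terms in (10) are positive, so $X\gtrsim b+\chi b^2$. The left side of (9) is $O(b^2+\chi b^3)$.

If only the start is a corner, then $|x_0|\le b/4$ and $\chi|x_0|\lesssim h/\gamma$. Hence $X\gtrsim b$, while the outgoing $\xi$ is bounded and $1/G'\lesssim b^2$. ∎

The positivity in the last two cases is what handles arbitrarily long visits to the layer. It comes from $u>0$ and from the growth of the pendulum's period with its amplitude.

We can now factor the derivative along a whole orbit. Fix a small $\kappa_0>0$. Call a reflected flight *strong* if $\kappa\ge\kappa_0$, and *weak* otherwise. Place *cuts* in the matrix product as follows:

- In every strong flight not adjacent to a deep block, cut between the factors of $L(\kappa/2)L(\kappa/2)$.
- In every block of chords next to a deep block, cut between the factors of $U(G/2)U(G/2)$.

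This rule is symmetric under time reversal.

**Lemma 3.** *Every regular orbit that meets the arcs outside the island has infinitely many cuts in both time directions. Between consecutive cuts its derivative is, up to sign, a matrix with positive entries. The upper left entry is at least $1$, and the product of the off-diagonal entries is at least some $c_0>0$.*

*Proof.* A weak flight is nearly horizontal, with both ends near corners and $|\psi|\approx\pi/4$. Each neighbouring flight is nearly vertical. It is therefore a strong flight or a single chord spanning almost the whole arc.

The distances of a weak flight from its two centres add up to at most $2\sqrt{1+b^2}<2d$. So its neighbours cannot both be chords. Consequently, a stretch between consecutive strong flights is either one block, or contains a weak flight and at most four collisions, all with $|\psi|\approx\pi/4$.

Let $M$ be the matrix of such a stretch. If it is a single collision or a block of chords, then $M=U(G)$ with $G\ge2/R$, and $L(\kappa'/2)ML(\kappa/2)$ has the required properties. So do the factors $L(\kappa/2)U(G/2)$ and $U(G/2)L(\kappa/2)$.

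If the stretch contains a weak flight, or is a direct block that is not slow, its length is bounded. Then $M$ is within $O(b)$ of a bounded product of matrices $U(g)$ with $g\ge1$ and $L(\kappa)$ with $\kappa\ge0$. Hence $L(\kappa_0/2)ML(\kappa_0/2)$ has the required properties. Further multiplication by nonnegative $L$'s preserves them.

For a slow block that is not deep, we claim that $\beta=\partial\vartheta_m/\partial\psi_0$ is as large in modulus as we please, with $|\beta|\lesssim1/h$, while the other entries of $DP^m$ stay bounded.

If the block is in the layer, then $w\gtrsim K$ and $k=1$. It leaves the window at $s_0\ge w/2-2$ and returns at $s_m\le-w/2+2$. Equations (5) and (8) give bounded remaining entries and
$$|\beta|=2(s_0-s_m)+O(hw^2)\asymp w.$$

Otherwise, taking $\vartheta_0>0$, we have $v=\psi_0\gtrsim h$. With $\psi=vy$ and time step $v$, the map (2) approximates in $C^1$, with error $O(v)$ over bounded times, the system
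$$\dot\vartheta=-2y,\qquad \dot y=2(h/v)^2\sin\vartheta,\qquad (\vartheta,y)(0)=(\pi/4,1).$$
Its solution reaches $-\pi/4$ in bounded time with $y\ge1$. The Jacobi field $\dot\vartheta$ has no zero, so Sturm's theorem excludes conjugate points. Since $h/v$ ranges over a bounded set, $|\beta|\asymp1/v$ and the other entries are bounded. Choosing $K$ large and $\psi_*$ small proves the claim. The same approximation, together with (7), shows that no slow block outside the island is infinite.

By (1) and (2), $M$ is obtained from $DP^m$ by multiplying on both sides by bounded invertible upper triangular matrices, perturbed by $O(b)$. Thus $|M_{12}|\asymp|\beta|$ and the other entries of $M$ are bounded. The term containing $M_{12}$ dominates every entry of $L(\kappa'/2)ML(\kappa/2)$.

Finally, a deep block contributes $U(G'/2)\,Z\,U(G/2)$. By (9) this equals, entry by entry,
$$Z_{21}\begin{pmatrix}G'/2&GG'/4\\1&G/2\end{pmatrix}(1+o(1)),$$
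and both $G|Z_{21}|$ and $G'|Z_{21}|$ are large. ∎

Let $\mathcal C$ be the cone $\xi\eta\ge0$. By Lemma 3, each factor maps $\mathcal C$ strictly into itself. On $\mathcal C$ it does not decrease $|\xi|$, and it multiplies $Q=\xi\eta$ by at least $1+2c_0$. Wojtkowski's cone criterion [12] gives a positive Lyapunov exponent almost everywhere in the sea. To prove ergodicity we also need to control the corners.

**Lemma 4.** *A beam issuing from a corner lies in the interior of $\mathcal C$ at every cut, and never refocuses at a corner.*

*Proof.* The beam starts as $(1,R\cos\psi)$. Suppose it does not start with a slow block. Up to the first cut it meets only nonnegative matrices, or boundedly many $O(b)$ perturbations of them with $\cos\psi\ge1/2$. So it stays in the interior of $\mathcal C$. Note here that a first flight of reflected type cannot enter a deep block, because an entering flight meets the flat right beside its own starting point.

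If it starts with a slow block that is not deep, the large entry $\beta$ makes $|\eta/\xi|$ small on leaving the block. The factor $L(\kappa/2)$ then puts it in $\mathcal C$. If that block is deep, Lemma 2 shows that $U(G'/2)$ does so. Lemma 3 handles all later cuts.

By time reversal, a beam converging to a corner has $\xi\eta<0$ at every cut. Refocusing is therefore impossible if a cut separates the two corners. If there is no cut, there are two cases. Either the beam stays in $\mathcal C$, whereas focusing on arrival requires $\eta/\xi=-R\cos\psi<0$. Or the trajectory is one slow block, for which we have shown $\beta\ne0$. ∎

Let $\mathcal R_k^\pm$ be the set where $F^{\pm k}$ is singular, together with the boundary of phase space. Let $\mathcal S^\pm$ be the interior curves of $\mathcal R_1^\pm$. These sets are semialgebraic. By Lemma 4, the interior curves of $\mathcal R_k^+$ and $\mathcal R_l^-$ have no common arc. Only countably many interior points are therefore singular in both time directions.

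We apply the local ergodic theorem of Del Magno and Markarian [16]. Its standing bounds on derivatives hold for billiards [17]. Suppose that $F^l$ is regular at $x$, and that $V$ is a neighbourhood of $F^lx$ disjoint from $\mathcal R_n^-$. Suppose that $V\cup F^{-n}V$ carries a continuous invariant cone field whose quadratic form is multiplied by more than $9$ under $DF^n$. The theorem says that a neighbourhood of $x$ lies, modulo a null set, in one Bernoulli component, provided that:

- **L1.** Each $\mathcal R_k^\pm$ is a finite union of compact $C^2$ arcs meeting only at endpoints.
- **L2.** Tangents to $\mathcal R_k^-$ in $F^{-n}V$ lie in the cone, and tangents to $\mathcal R_k^+$ in $V$ lie in the complementary cone.
- **L3.** Almost every point of $\mathcal S^-$ has, for each $A>0$, a neighbourhood $W$ and a regular iterate $F^p$ with the following property. There is a continuous invariant cone field on $W\cup F^pW$, jointly invariant with the first, such that $Q(DF^pv)>A|v|^2$ on its cones over $W$. The same holds for $\mathcal S^+$ in reversed time.
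- **L4.** The norm of $DF^{-k}$ along unstable manifolds through $V$ is uniformly bounded whenever the image point lies near $\mathcal S^-$. The same holds for stable manifolds and $\mathcal S^+$ in reversed time.

Take $x$ on an arc, in the sea, with regular forward orbit. All our estimates allow $\kappa_0$ and $K$ to vary in small intervals. Choose them so that neither threshold is attained along the orbit of $x$, or along the orbit of almost any point of $\mathcal S^\pm$. This excludes only countably many values, and it makes the cuts locally constant along those orbits.

Choose $l$, $n$ and a small $V$ so that the closures of $V$ and $F^{-n}V$ have five cuts in their regular past and future, with many cuts between the two sets. Define the cone field by transporting $\mathcal C$ from the last cut. Lemma 3 gives invariance and the factor $9$, and Lemma 4 gives L2.

For L1, the singular sets consist of finitely many analytic arcs traced by beams from corners, and only their ends need checking. Parametrize a beam by its initial angle $t$, with the end at $t=0$. Its unfolded lines form an immersed analytic family up to $t=0$, until the limiting line first becomes tangent to an arc.

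If a limiting line runs along a flat, the collision abscissa is a bounded quotient of analytic functions. It is therefore analytic, and boundedness forces $\varphi'(0)\ne0$, so the curve is immersed.

A tangency with an arc occurs at a corner. The subsequent collisions then have a common $\cos\psi=\theta$ and polar angles $\varphi\pm(2i-1)\arcsin\theta+{\rm const}$, with $\theta^2$ analytic in $t$. If the zero of $\theta^2$ is simple, $\theta$ is a regular parameter. Otherwise $\varphi'(0)\neq0$. Since the line cuts off a short arc of the circle containing the corner, $\theta\gtrsim|t|$. The zero is then double, and $\theta$ is analytic on one side with nonzero derivative. This proves L1.

For L3, almost every $x'\in\mathcal S^-$ has a regular forward orbit with infinitely many cuts. On a neighbourhood $W$ of $x'$, pull back $\mathcal C$ from the third cut. On $F^pW$, transport it from the last cut. Lemma 3 gives the required growth for large $p$.

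Cones obtained from cuts are mapped into one another whenever those cuts occur in order. The point $x'$ is not periodic, and its orbit cannot reach the closure of $V\cup F^{-n}V$ before the third cut. So the order is respected for small $W$, which gives both invariance conditions.

For L4 we fix $b$ and allow constants to depend on it. An unstable vector lies in $\mathcal C$ at every cut. By (1), its norm at an arc collision is comparable to $|\xi_{\rm in}|+|\xi_{\rm out}|$. We claim that between two cuts this norm increases up to a bounded factor, and lies between constant multiples of $|\xi|$ at those cuts. There are four cases.

1. On a block of chords entered in $\mathcal C$, $|\xi|$ increases.
2. Apart from blocks of chords and deep blocks with $w<b/20$, every stretch has boundedly many collisions, none near grazing. The claim follows from the entries found in Lemma 3.
3. In a deep block with $w<b/20$, the vector $(\delta I,\delta\zeta)$ is comparable, component by component, to the entering $\xi$ times $(b,\,1+\chi_ib)$. Here $\chi_i$ is the increasing partial shear from (8).
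4. After any deep block, Lemma 2 and its proof give $|\xi|\lesssim|\eta|$. On the following chords $\delta\psi$ is constant and $\delta\vartheta$ changes by $-2\delta\psi$ per step. The norm at the $i$th collision is thus comparable to $i|\delta\psi|$.

Since $|\xi|$ does not decrease from cut to cut, unstable vectors cannot contract by more than a fixed factor between arc collisions.

At any collision the norm is $\gtrsim|\xi|+|q|$. The reverse bound holds at flat collisions near $\mathcal S^-$, since these are far from grazing. Along a flight, $|\xi|+|q|$ increases up to a bounded factor, because long flights start with $\eta/\xi\ge-\kappa_0/2$. At the start of a reflected flight it is comparable to the norm at the preceding arc collision. Thus the bound extends to flat collisions, and L4 follows. The stable statements in L3 and L4 follow by time reversal.

The local theorem now applies at every interior sea point on the arcs, apart from a countable set. For points regular only in the past we reverse time. The island splits the phase space of each arc into two connected open halves, and removing a countable set leaves them connected. Each of the four halves therefore lies in one Bernoulli component.

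A nearly vertical ray can leave either half of the right arc and meet the flats any large number of times. It arrives in one half or the other of the left arc according to the parity of that number. So all four halves belong to one ergodic component. Chords map an open subset of each half into that same half, so this component has period one. Almost every point on the flats reaches an arc. Hence $F$ is Bernoulli on the whole sea, and the Theorem is proved. ∎

We come to the quantum billiard. Let $\phi_j$ be an orthonormal basis of Dirichlet eigenfunctions, ordered by energy, either of $D$ or of its quarter. The latter are the odd-odd states computed in [3].

**Corollary.** *For $\lambda\in E$ there are weights $c_j\in[0,1]$, with Cesàro mean $1-\rho(\lambda)$, such that along a set of indices of density one*
$$\langle A\phi_j,\phi_j\rangle-c_j\,\langle a\rangle_{\rm sea}\longrightarrow0.$$
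*Here $A$ is any zeroth-order pseudodifferential operator supported in the interior of the table, whose symbol $a$ is compactly supported in the sea, and $\langle a\rangle_{\rm sea}$ is the Liouville average of $a$ over the sea. In particular, the states with $c_j<1-\varepsilon$ have upper density at most $\rho(\lambda)/\varepsilon$.*

*Proof.* Galkowski [18] proved the following for piecewise smooth domains. If the flow is ergodic on an invariant set of positive measure whose boundary is null, then along a subsequence of density one every defect measure restricts on that set to a multiple of Liouville measure. The Theorem supplies this hypothesis for the sea. It also holds for the quarter table, whose flow is a factor.

Fix a self-adjoint $A_0$ of the stated kind with $\langle a_0\rangle_{\rm sea}=1$, and put $c_j=\langle A_0\phi_j,\phi_j\rangle$. The convergence follows by passing to defect measures. These have mass at most one, so truncating $c_j$ to $[0,1]$ changes it by $o(1)$ along the subsequence.

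The local Weyl law [19] says that the Cesàro mean of $\langle A_0\phi_j,\phi_j\rangle$ is the average of $a_0$ over the whole energy shell. This is $1-\rho(\lambda)$. The last assertion is Markov's inequality. ∎

In conclusion, the picture of one island in one chaotic sea, observed numerically in [3], holds exactly for a set of parameters of full dimension accumulating at $\lambda_c$. Along this set the eigenfunctions are uniform on the sea, and their mean missing weight vanishes like $(\lambda_c-\lambda)^{1/2}$. This is a proved sense in which the quantum transition is not smooth.

The set $E$ comes from badly approximable numbers, and we do not claim that it has positive measure. We have not analysed the thin resonant layers inside the island, and we prove nothing about level spacings. If the Berry–Robnik formula is accepted, the spacing density at zero is $2\rho-\rho^2$. Part (c) then gives it infinite slope at $\lambda_c$, consistent with the jump reported near $\lambda=0.36$ in [3].

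---

[1] I. C. Percival, J. Phys. B **6**, L229 (1973).

[2] M. V. Berry and M. Robnik, J. Phys. A **17**, 2413 (1984).

[3] S. Rim, S.-Y. Lee, E.-S. Yim and C. H. Lee, arXiv:chao-dyn/9808019.

[4] M. Wojtkowski, Commun. Math. Phys. **80**, 453 (1981).

[5] C. Liverani, *Birth of an elliptic island in a chaotic sea*, Math. Phys. Electron. J. **10** (2004).

[6] L. A. Bunimovich, Chaos **11**, 802 (2001).

[7] L. A. Bunimovich, G. Casati, T. Prosen and G. Vidmar, arXiv:1802.09764.

[8] P. Bálint, M. Halász, J. Hernández-Tahuilán and D. P. Sanders, arXiv:1006.3104.

[9] OpenAI, *Positive metric entropy for the standard map at large parameters*, preprint (2026).

[10] *Density of positive metric entropy in convex billiards*, arXiv:2612.45986.

[11] W. Fan and B. Hasselblatt, arXiv:2610.28247.

[12] L. A. Bunimovich, Commun. Math. Phys. **65**, 295 (1979); M. Wojtkowski, Ergodic Theory Dynam. Systems **5**, 145 (1985); Commun. Math. Phys. **105**, 391 (1986).

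[13] A. I. Neishtadt, J. Appl. Math. Mech. **48**, 133 (1984); G. Benettin and A. Giorgilli, J. Stat. Phys. **74**, 1117 (1994).

[14] R. de la Llave, A. González, À. Jorba and J. Villanueva, Nonlinearity **18**, 855 (2005).

[15] V. Jarník, Prace Mat.-Fiz. **36**, 91 (1928–29).

[16] G. Del Magno and R. Markarian, Ergodic Theory Dynam. Systems **33**, 983 (2013); arXiv:1010.1229.

[17] A. Katok and J.-M. Strelcyn, Lecture Notes in Mathematics **1222** (Springer, 1986).

[18] J. Galkowski, J. Spectr. Theory **4**, 65 (2014); arXiv:1209.2968, Theorem 4.

[19] S. Zelditch and M. Zworski, Commun. Math. Phys. **175**, 673 (1996).
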